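\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\G{\mathcal G}\def\K{\mathcal K}\def\D{\mathcal D}\def\h{\mathfrak h}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\dist}{dist}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Intense currents in line-tied RMHD]{Intense currents in line-tied reduced magnetohydrodynamics: the driven Parker problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Parker's model of a coronal loop: reduced magnetohydrodynamics (RMHD) between two plates, driven by a smooth motion of the magnetic footpoints. It has long been debated whether such a motion must create intense currents when the resistivity $\eta$ is small, or whether chaotic field lines allow reconnection with currents of size $|\log\eta|$. We prove lower bounds on the time average of the peak current, valid for all weak solutions, all initial data and all viscosities. The bound is $c/\eta$ for generic steady motions, and for generic time-periodic motions among those with an elliptic orbit. This order is optimal. Negative powers of $\eta$ are obtained for generic periodic motions, for all chaotic periodic motions, and for random alternating shears. Whenever the transverse field stays bounded, every periodic motion with nontrivial period map forces currents of size $1/\eta$, and bounded ideal solutions must be discontinuous. A version for compressible MHD is also given. The proofs compare the reconnection voltage with Hofer's distance between field line mappings.
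\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The RMHD equations \cite{KP,St} describe a plasma threaded by a strong magnetic field. Besse and Cheverry \cite{BC} have derived them from compressible MHD at the level of global weak solutions. One of their main uses in astrophysics is to test Parker's proposal \cite{P72,P88} that slow motions of the solar surface necessarily produce current sheets in the corona. We study this question for global weak solutions.

\subsection{The driven system}
Let $\T^2=(\R/2\pi\Z)^2$ and $\Omega=\T^2\times(0,1)$, with coordinates $p=(x,y)$ and $z$. The operators $\nabla$, $\Delta$ and $\nabla^\perp=(\partial_y,-\partial_x)$ act on $p$ only. The transverse velocity and magnetic field are $u=\nabla^\perp\phi$ and $b=\nabla^\perp\psi$, where $\phi$ and $\psi$ have zero mean on $\T^2$. Up to its sign, the current density is $j=\Delta\psi$. The equations are
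\begin{equation}\label{rmhd}
\left\{\begin{aligned}
&\partial_tu-\partial_zb+u\cdot\nabla u-b\cdot\nabla b+\nabla\pi=\mu\Delta u,\\
&\partial_t\psi-\partial_z\phi+u\cdot\nabla\psi=\eta j .
\end{aligned}\right.
\end{equation}
This is the perpendicular system of \cite{BC} without parallel diffusion, as is customary for coronal loops. The field lines are tied to two plates, the upper one being stirred:
\begin{equation}\label{bc}
\phi|_{z=0}=0,\qquad \phi|_{z=1}=H(t,p).
\end{equation}
The \emph{driver} $H$ is smooth, has zero mean, and does not depend on $\mu$ or $\eta$. Each of its derivatives in $p$ is bounded on $\R_+\times\T^2$. We measure the transverse field and the peak current by
\[
M(t)=\int_0^1\|b(t,\cdot,z)\|_{L^\infty}\,dz,\qquad
J(t)=\int_0^1\|j(t,\cdot,z)\|_{L^\infty}\,dz .
\]
The Biot--Savart law gives $M\le CJ$. The problem is to decide how large $J$ must be, in the long run, when $\eta$ is small.

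\subsection{Global overview}
\subsubsection{Preceding results}
Parker \cite{P72} argued that braided fields develop tangential discontinuities. Van Ballegooijen \cite{vB} proposed instead a gradual cascade under random footpoint motions. Random shears were simulated in \cite{MSV}, and steady drivers in \cite{RVED}. Boozer and Elder \cite{BE} predicted that, for chaotic drivers, the exponential separation of field lines permits reconnection with a current that is only logarithmic in $1/\eta$. Huang and Bhattacharjee \cite{HB} tested this on \eqref{rmhd}--\eqref{bc} with a quasi-periodic driver, and observed a peak current roughly proportional to $1/\eta$. We know of no earlier proof of a lower bound that decides between these scalings.

The known topological estimates concern other quantities. Berger \cite{Be} bounds the energy of a given braid from below. Enciso and Peralta-Salas \cite{EP} find obstructions to ideal relaxation in toroidal domains. Eyink and Aluie \cite{EA} show that singularities are necessary for flux conservation to fail in the ideal limit, without showing that it does fail.

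\subsubsection{The topological complications}
No conservation law is available here. The helicity $\int_\Omega\psi$ vanishes identically, and the electromotive term $u\cdot\nabla\psi$ has no sign. Moreover, a tiny resistivity can displace chaotic field lines by a distance of order one. One therefore needs a distance between field line mappings that is insensitive to exponential stretching. Hofer's metric has this property, because it is invariant under conjugation.

That field lines slip along a Hamiltonian flow generated by the parallel voltage goes back to Hesse and Schindler \cite{HS}; see also \cite{YH}. In symplectic geometry, the corresponding link between curvature and Hofer's norm is due to Polterovich \cite{Po}. We extend it to weak solutions and combine it with lower bounds on the Hofer distance from the footpoint motion to all mappings produced by moderate fields. For the latter we use arguments of Hofer \cite{Ho} and Ostrover \cite{Os}. We also use a finite-dimensional form of the crossing energy and of the orbit counting of \cite{GG,CGG}, with constants explicit enough to treat random motions.

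\subsubsection{Plan of the work}
Section~\ref{s:res} contains the statements, and Section~\ref{s:phys} their physical meaning. Section~\ref{s:map} deals with the field line mapping, and Section~\ref{s:foot} with the footpoint motion. The proofs are completed in Section~\ref{s:end}. Two appendices contain auxiliary results and the construction of weak solutions.

\section{Main results}\label{s:res}

\subsection{Notation}
We fix an arbitrary sequence $T_k\to\infty$ and put, for $V\ge0$,
\[
\av V=\limsup_{k\to\infty}\frac1{T_k}\int_0^{T_k}V(t)\,dt\in[0,\infty].
\]
Constants $c,C>0$ may depend on the driver. They never depend on $(T_k)$, $\mu$, $\eta$ or the solution. Our lower bounds on $\av J$ therefore also hold for the lower limit of the averages as $T\to\infty$.

Let $\G$ be the group of time-one maps on $\R^2$ of the vector fields $\nabla^\perp K$, with $K\in C^\infty([0,1]\times\T^2)$. We say that $K$ \emph{generates} this map. Elements of $\G$ have zero mean displacement, so $\G$ is identified with the group of Hamiltonian diffeomorphisms of $\T^2$. With $\osc=\max_p-\min_p$, Hofer's norm and distance are
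\[
\|g\|=\inf\Big\{\int_0^1\osc K_t\,dt:\ K\text{ generates }g\Big\},\qquad
\dist(g,g')=\|g^{-1}g'\| .
\]
The norm is subadditive, and invariant under inversion and conjugation. If $g_t$ and $g_t'$ are the flows of $K$ and $K'$, then $g_t^{-1}g_t'$ is the flow of $(K_t'-K_t)\circ g_t$. Hence
\begin{equation}\label{lip}
\dist(g_T,g_T')\le\int_0^T\osc(K_t'-K_t)\,dt .
\end{equation}

Let $f_{s,t}\in\G$ be the flow of $\nabla^\perp H$ from time $s$ to time $t$. Let $\mathcal P$ be the Fr\'echet space of drivers of period $1$ in time. For $H\in\mathcal P$, the \emph{period map} is $f=f_{0,1}$, and its stable Hofer norm is
\[
\h(H)=\lim_{n\to\infty}\|f^n\|/n=\inf_{n\ge1}\|f^n\|/n .
\]
Let $\mathcal E\subset\mathcal P$ be the open set of drivers for which $f$ has an elliptic periodic point on $\T^2$, that is, one with nonreal multipliers.

Finally, fix $A>0$ and $\chi\in C_c^\infty(0,\frac12)$ with integral $1$. The \emph{random driver} is
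\begin{equation}\label{random}
H=A\sum_{k\ge0}\big[\chi(t-k)\cos(y+\theta_{2k})+\chi(t-k-\tfrac12)\cos(x+\theta_{2k+1})\big],
\end{equation}
where the phases $\theta_k$ are independent and uniformly distributed modulo $2\pi$.

\subsection{Weak solutions}
Let $\eta\ge0$. A \emph{kinematic solution} is a pair $(\phi,\psi)$ with $u,b\in L^2_{\rm loc}(\R_+;L^2(\Omega))$ such that
\begin{equation}\label{weak}
\int_0^\infty\!\!\int_\Omega\big(\psi\,\partial_t\zeta-\phi\,\partial_z\zeta+\eta\psi\Delta\zeta-\zeta\,u\cdot\nabla\psi\big)
+\int_0^\infty\!\!\int_{\T^2}H\zeta|_{z=1}=0
\end{equation}
for all $\zeta\in C_c^\infty((0,\infty)\times\T^2\times[0,1])$. This encodes the second equation of \eqref{rmhd} together with \eqref{bc}.

For $\mu,\eta>0$, a \emph{weak solution} is a kinematic solution that also satisfies the first equation of \eqref{rmhd} in distributions, with
\[
u,b\in L^\infty_{\rm loc}(\R_+;L^2(\Omega)),\qquad
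\nabla u,\nabla b\in L^2_{\rm loc}(\R_+;L^2(\Omega)).
\]
Global weak solutions exist for all data of finite energy (Appendix~\ref{s:ex}). The momentum equation is used nowhere else, so it may be modified at will.

\subsection{The reduced case}

\begin{theorem}[Currents of size $1/\eta$]\label{T1}
Let $H\in\mathcal P$. Every weak solution satisfies
\begin{equation}\label{main}
\av J\ \ge\ \frac{\h(H)}{2\eta}.
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] We have $\h>0$ on an open and dense subset of $\mathcal E$.
\item[(ii)] Let $H$ be steady. Suppose that it ranges over an interval of length $Q$ on an annulus filled with regular noncontractible streamlines. Then $\h(H)\ge Q$. Such an annulus exists for an open and dense set of steady drivers.
\item[(iii)] For $H=\cos y$ and all $\mu,\eta>0$, a smooth solution achieves equality in \eqref{main}.
\end{itemize}
\end{theorem}

The next statement requires neither an elliptic orbit nor $\h>0$.

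\begin{theorem}[General periodic drivers and random drivers]\label{T2}
Let $0<\eta\le\frac12$. The following hold for every weak solution. The inequalities containing $\av M$ are asserted when $\av M<\infty$.
\begin{itemize}
\item[(a)] Let $H\in\mathcal P$ with $f\ne{\rm id}$. For each $M_0$ there is $c(M_0)>0$ such that
\[
\av M\le M_0\quad\Longrightarrow\quad\av J\ge c(M_0)/\eta .
\]
\item[(b)] For $H$ in an open and dense subset of $\mathcal P$,
\[
\eta\av J(1+\av M)\ge c,\qquad\av J\ge c\,\eta^{-1/2}.
\]
\item[(c)] For every $H\in\mathcal P$ whose period map has positive topological entropy,
\[
\eta\av J(1+\av M)^2\ge c,\qquad\av J\ge c\,(\eta|\log\eta|)^{-1/2}.
\]
\item[(d)] For almost every realization of \eqref{random}, with $c=c(A,\chi)$,
\[
\eta\av J(1+\av M)^{14}\ge c,\qquad\av J\ge c\,\eta^{-1/15}.
\]
The exceptional set does not depend on $\mu$, $\eta$ or the solution.
\end{itemize}
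\end{theorem}

Let $o_\ell(u)(t,p,z)$ be the root mean square deviation of $u(t,\cdot,z)$ from its average on the disc $B(p,\ell)$. Put
\[
\Gamma_\ell(t)=\int_0^1\sup_p\big[o_\ell(u)\,o_\ell(b)\big]\,dz .
\]

\begin{theorem}[Discontinuities]\label{T3}
Let $H$ be as in {\rm(a)} or {\rm(d)}, and let $M_0>0$. There is $c>0$ such that every kinematic solution with $\eta\ge0$ and $\av M\le M_0$ satisfies
\[
\av{\Gamma_\ell}\ge c\qquad\text{whenever }\ \eta/c<\ell\le c .
\]
If $\eta=0$ and $u,b\in L^\infty(\R_+\times\Omega)$, then, for a set of $(t,z)$ of positive measure, $u(t,\cdot,z)$ and $b(t,\cdot,z)$ have a common point of discontinuity.
\end{theorem}

A function is called discontinuous at $p$ if its essential oscillation on $B(p,r)$ does not tend to $0$ with $r$.

\subsection{The compressible case}
Consider smooth three-dimensional fields on $\R_+\times\T^2\times[0,L]$ with
\begin{equation}\label{mhd}
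\partial_tB+\operatorname{curl}E=0,\qquad\operatorname{div}B=0,\qquad
E=B\times v+\eta\operatorname{curl}B .
\end{equation}
The velocity $v$ is arbitrary. In particular it may come from compressible MHD with any pressure law. Line-tying to conducting plates means that
\begin{equation}\label{bc3}
B_3=1\ \text{ for }z\in\{0,L\},\qquad(E_1,E_2)|_{z=0}=0,\qquad(E_1,E_2)|_{z=L}=\nabla H .
\end{equation}

\begin{theorem}[Full MHD]\label{T4}
Let $H$ be as in {\rm(b)}, with $k=1$, or as in {\rm(d)}, with $k=14$. Assume \eqref{mhd}--\eqref{bc3}. Assume also that, at all times, each field line issued from the lower plate reaches the upper one and has length at most $\Lambda$, where $\Lambda\ge1$. Then
\[
\av{\|\operatorname{curl}B\|_{L^\infty}}\ge c\,\Lambda^{-k-1}/\eta .
\]
\end{theorem}

\begin{remark}
These results concern the driven, time-dependent problem and the peak current. They do not settle the existence of smooth static equilibria, and they give no uniform lower bound on the total heating $\eta\int_\Omega j^2$. The exponents in Theorem~\ref{T2} are not claimed to be optimal. Part {\rm(a)}, and the corresponding case of Theorem~\ref{T3}, use the recent preprint \cite{AS}. The other statements do not.
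\end{remark}

\section{Physical motivations and scaling}\label{s:phys}
In \eqref{rmhd}, $1/\eta$ is the Lundquist number. The integral of $\eta j$ along a field line is the voltage that measures three-dimensional reconnection \cite{HS}, and $\eta J$ bounds it. The proof of Theorem~\ref{T1} shows that the mean voltage cannot fall below a number fixed by the footpoint motion. This is fast reconnection, with the scaling observed in \cite{HB}. Theorem~\ref{T2} excludes a logarithmic bound on the long-time peak current for every chaotic periodic driver. In case (b) it gives $\av{\eta J^2}\ge c$, so the peak Ohmic heating does not vanish with $\eta$.

The order $1/\eta$ is attained. For $H=\cos y$, put
\[
a(z)=\frac{\sinh(\sqrt{\mu\eta}\,z)}{\sinh\sqrt{\mu\eta}},\qquad
\phi=a(z)\cos y,\qquad\psi=\eta^{-1}a'(z)\cos y .
\]
The nonlinear terms vanish and $a''=\mu\eta a$, so \eqref{rmhd}--\eqref{bc} hold. Here $\eta J=\int_0^1a'=1$, while the annulus $0<y<\pi$ has $Q=2$. Thus Theorem~\ref{T1}(iii) follows from \eqref{main} and (ii).

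\section{Analysis of the field line mapping}\label{s:map}
For $1\le R<\infty$ and $1\le R'\le\infty$, let $\K(R,R')\subset\G$ consist of the maps generated by some $\Psi$ with
\[
\int_0^1\|\nabla\Psi_t\|_{L^\infty}dt\le R,\qquad\int_0^1\|\Delta\Psi_t\|_{L^\infty}dt\le R' .
\]
These integrals are invariant under reparametrization of time, and they add under concatenation. Clearly
\[
\K(R,R')\subset\D(R):=\{F\in\G:\ \sup|F-{\rm id}|\le R\}.
\]

\subsection{Smooth fields}
We first compute the motion of the upper ends of the field lines.

\begin{lemma}\label{L1}
Let $\phi,\psi$ be smooth for $z_0\le z\le z_1$, with $\phi|_{z=z_0}=0$. Put $\mathcal R=\partial_t\psi-\partial_z\phi+u\cdot\nabla\psi$. Let $F_t\in\G$ be the map obtained by integrating $dp/dz=b(t,p,z)$ from $z_0$ to $z_1$. Then $t\mapsto F_tF_s^{-1}$ is the flow of $\phi|_{z=z_1}+K$, where
\[
\osc K_t\le\int_{z_0}^{z_1}\osc\mathcal R(t,\cdot,z)\,dz .
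\]
\end{lemma}

\begin{proof}
Let $\Phi_{t,z}$ be the flow of $b(t,\cdot,\cdot)$ from $z_0$ to $z$, and let $w=\partial_t\Phi\circ\Phi^{-1}$. Differentiating $\partial_z\Phi=b\circ\Phi$ in $t$ gives
\[
\partial_zw+b\cdot\nabla w-w\cdot\nabla b=\partial_tb,\qquad w|_{z=z_0}=0 .
\]
Since $b$ is divergence free, the solution is $w=\nabla^\perp\vartheta$, where $(\partial_z+b\cdot\nabla)\vartheta=\partial_t\psi$ and $\vartheta|_{z=z_0}=0$. As $u\cdot\nabla\psi=-b\cdot\nabla\phi$, we have $(\partial_z+b\cdot\nabla)(\vartheta-\phi)=\mathcal R$. Thus $K=(\vartheta-\phi)|_{z=z_1}$ satisfies
\[
K_t\circ F_t=\int_{z_0}^{z_1}\mathcal R(t,\Phi_{t,z},z)\,dz .\qedhere
\]
\end{proof}

\subsection{Weak solutions}
Consider a kinematic solution with $\av M<\infty$. In the rest of this section, $J$ is replaced by $+\infty$ unless $\av J<\infty$. A locally integrable function $V\ge0$ is called a \emph{voltage} if, for almost every $s>0$ and every integer $n\ge1$,
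\begin{equation}\label{volt}
\dist\Big(f_{s,s+n},\ \K\big(1+M(s)+M(s+n),\,1+J(s)+J(s+n)\big)\Big)\le\int_s^{s+n}V\,dt .
\end{equation}

\begin{lemma}\label{L2}
For $0<\ell\le1$, the function $C(\Gamma_\ell+\ell+\eta M/\ell)$ is a voltage. For a weak solution with $\av J<\infty$, the function $2\eta J$ is a voltage.
\end{lemma}

\begin{proof}
Extend $(\phi,\psi)$ by $(0,0)$ for $z<0$ and by $(H,0)$ for $z>1$. By \eqref{weak}, the induction equation then holds in distributions for $z\in\R$. Mollify in $p$ with a standard kernel supported in $B(0,\ell)$. The fields $(\phi_\ell,\psi_\ell)$ have the residual
\[
\mathcal R_\ell=\eta j_\ell+u_\ell\cdot\nabla\psi_\ell-(u\cdot\nabla\psi)_\ell ,
\]
which vanishes for $z\notin[0,1]$. As in \cite{CET,EA}, the last two terms form a covariance. It is bounded by $Co_\ell(u)o_\ell(b)$. Therefore
\begin{equation}\label{res}
\int\osc\mathcal R_\ell\,dz+\osc(H-H_\ell)\le\eta\min\{2J,CM/\ell\}+C\Gamma_\ell+C\ell .
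\end{equation}

Now mollify in $(t,z)$ at a scale $\varepsilon$. As functions of $(t,z)$, both $\phi_\ell$ and $\psi_\ell$ belong to $L^2_{\rm loc}$ with values in $C^2(\T^2)$. Hence the new residual tends to $\mathcal R_\ell$ in $L^1_{\rm loc}$ with values in $C(\T^2)$. Apply Lemma~\ref{L1} on $-1\le z\le2$. The stream function at $z=2$ tends to $H_\ell$, locally uniformly. By \eqref{lip}, the upper limit as $\varepsilon\to0$ of $\dist(f_{s,s+n},F_{s+n}F_s^{-1})$ is at most the integral of \eqref{res} over $[s,s+n]$.

The map $F_t$ is generated by the mollified $\psi(t)$, with $z$ as time. The integrals in $z$ of the sup norms of its gradient and Laplacian are bounded by the time mollifications of $M$ and $J$. If $s$ and $s+n$ are Lebesgue points, then $F_{s+n}F_s^{-1}$ belongs to the set in \eqref{volt} for small $\varepsilon$. So the right-hand side of \eqref{res} is a voltage.

For a weak solution, the Poincar\'e inequality in two dimensions gives
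\[
o_\ell(u)\,o_\ell(b)\le C\|\nabla u\|_{L^2(B(p,\ell))}\|\nabla b\|_{L^2(B(p,\ell))}.
\]
For almost every $(t,z)$, this tends to $0$ uniformly in $p$. By dominated convergence, $\Gamma_\ell\to0$ in $L^1_{\rm loc}$. Letting $\ell\to0$ in \eqref{volt} proves the second claim.
\end{proof}

\subsection{Passage to the time average}

\begin{lemma}\label{L3}
Let $V$ be a voltage.
\begin{itemize}
\item[1.] If $H\in\mathcal P$, then $\av V\ge\h(H)$.
\item[2.] Put $R=C_0(1+\av M)$ and $R'=C_0(1+\av J)$, where $C_0$ depends only on bounds for $\nabla H$ and $\Delta H$. Suppose that, for some $n$ and $\delta$,
\begin{equation}\label{far}
\dist\big(f_{i,i+n},\K(R,R')\big)\ge\delta
\end{equation}
for a set of integers $i$ of lower density at least $\frac12$. Then $\av V\ge\delta/(4n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Elements of $\K(R,\infty)$ have norm at most $CR$. In the periodic case $f_{s,s+n}$ is conjugate to $f^n$. So \eqref{volt} gives
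\[
n\h(H)\le\int_s^{s+n}V+C\big(1+M(s)+M(s+n)\big).
\]
Averaging over $s\in[0,T_k-n]$ yields $\h(H)\le\av V+C(1+2\av M)/n$. Let $n\to\infty$ to obtain point 1.

For point 2, let $T=T_k$ be large. By Chebyshev's inequality, each of the conditions $M(t)\le20(1+\av M)$ and $J(t)\le20(1+\av J)$ fails on a subset of $[0,T]$ of measure at most $T/20$. Hence there is a set of $s\in[0,T-n]$, of measure at least $T/4$, such that both conditions hold at $s$ and at $s+n$, and $i=\lfloor s\rfloor$ satisfies \eqref{far}. We have
\begin{equation}\label{shift}
f_{i,i+n}=f_{i+n,s+n}^{-1}\,f_{s,s+n}\,f_{i,s},
\end{equation}
and the two outer factors belong to a fixed $\K(C,C)$. The distance is invariant under left and right multiplication. For $C_0$ large, \eqref{volt} and \eqref{far} thus imply $\int_s^{s+n}V\ge\delta$. Integrating in $s$ gives $n\int_0^TV\ge\delta T/4$.
\end{proof}

\section{Analysis of the footpoint motion}\label{s:foot}

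\subsection{Linear growth}\label{ss:lin}
We prove statements (i) and (ii) of Theorem~\ref{T1}. The quoted facts (F1)--(F6) are stated in Appendix~\ref{s:tools}.

\begin{proof}[Proof of {\rm(ii)}]
This is the classical displacement argument in the universal cover; see \cite{Pb}. Let $I$ be a compact interval of values taken by $H$ in the annulus. Choose a transversal arc $\gamma:I\to\R^2$ in its lift, with $H(\gamma(a))=a$. The map $(t,a)\mapsto f_{0,t}(\gamma(a))$ preserves area. It is injective, because the lifted streamlines are not closed. So $f^n$ displaces from itself the image of $(0,n)\times\operatorname{int}I$, which is a disc of area $n|I|$.

Take any Hamiltonian generating $f^n$, normalize it to have zero mean, and cut it off far away in $\R^2$. Its oscillation does not increase, and the disc is still displaced. By (F1), $\|f^n\|\ge n|I|$. Hence $\h(H)\ge Q$.

Having a regular noncontractible streamline is an open condition. It holds for every Morse function with distinct critical values, since the Reeb graph of such a function on $\T^2$ contains a cycle.
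\end{proof}

\begin{proof}[Proof of {\rm(i)}]
We start with Ostrover's argument \cite{Os}. Let $w\in\G$ displace a set $U\subset\T^2$ from itself, and let $g_t$ be the flow of a Hamiltonian $K$ supported in $U$. Then
\begin{equation}\label{cal}
\|g_T\|\ge\frac1{4\pi^2}\Big|\int_0^T\!\!\int_{\T^2}K\Big| .
\end{equation}
Indeed, $wg_t$ has the same fixed points on $\T^2$ as $w$, all outside $U$. Its action spectrum is that of $w$, translated by $\pm(4\pi^2)^{-1}\int_0^t\int K$ because of the normalization to zero mean. This spectrum is nowhere dense, so the continuous function $t\mapsto\sigma(wg_t)$ from (F2) undergoes the same translation. The Lipschitz property of $\sigma$ gives \eqref{cal}.

By a small local perturbation and Lemma~\ref{gen}, the drivers with an elliptic point satisfying the assumptions of (F3) are dense in $\mathcal E$. Fix such a driver $H_0$ and such a point $p_0$. Let $U$ be a neighborhood of its orbit, small enough to be displaced by an element of $\G$. By (F3), there are a disc $U_0\ni p_0$ and a neighborhood $\mathcal U$ of $H_0$ with $f^k(U_0)\subset U$ for all $k\in\Z$ and $H\in\mathcal U$.

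Choose a time-periodic $h\ge0$, $h\ne0$, supported near $(t,p)=(0,p_0)$. Shrinking $\mathcal U$ and this support, we may assume that $h_t\circ f_{0,t}$ is supported in $U$ for all $t\ge0$ and $H\in\mathcal U$. Let $f'$ be the period map of $H+sh$, where $s>0$. (Subtracting the mean of $h$ does not affect the flow.) Then $f^{-n}f'^{\,n}$ is the flow at time $n$ of $sh_t\circ f_{0,t}$. By \eqref{cal},
\begin{equation}\label{pair}
\h(H)+\h(H+sh)\ge\frac s{4\pi^2}\int_0^1\!\!\int_{\T^2}h>0\qquad(H\in\mathcal U).
\end{equation}

The function $\h$ is an infimum of continuous functions, so $Z=\{\h=0\}$ is a $G_\delta$ set. Suppose that $Z$ were dense in a nonempty open set $\mathcal U'\subset\mathcal U$. For small $s$, both $Z$ and $Z-sh$ would be residual in the nonempty open set $\mathcal U'\cap(\mathcal U'-sh)$. They would meet there by Baire's theorem, contradicting \eqref{pair}. Hence $\mathcal E\setminus\overline Z$ is dense in $\mathcal E$.
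\end{proof}

\subsection{Arbitrary periodic drivers}

\begin{lemma}\label{La}
If $f\ne{\rm id}$, there is $\delta>0$ such that, for each $R$, we have $\dist(f^n,\K(R,\infty))\ge\delta$ for some $n\ge1$.
\end{lemma}

\begin{proof}
The set $\K(R,\infty)$ is totally bounded. Indeed, mollifying $\Psi$ in $p$ at scale $\lambda$ moves the time-one map by at most $2\lambda R$, by \eqref{lip}. For fixed $\lambda$, the resulting maps and their inverses are bounded in $C^2$, by Gronwall's lemma. They are therefore totally bounded in $C^1$, and hence for Hofer's distance by Lemma~\ref{gen}. By (F4), the maps $f^n$ are at mutual distances at least $4\delta$, for some $\delta>0$. Only finitely many of them can lie within $\delta$ of a totally bounded set.
\end{proof}

\subsection{A discrete action}
Quantitative bounds come from orbits that survive small perturbations in Hofer's distance. A function $S\in C^\infty(\T^2)$ is a \emph{generating function} of the map $(x,y)\mapsto(X,Y)$ if the graph of this map is given by
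\begin{equation}\label{gf}
X-x=\partial_yS(X,y),\qquad Y-y=-\partial_XS(X,y).
\end{equation}
We always require $|\partial_X\partial_yS|\le\frac12$.

Let $G=g_{N-1}\cdots g_0\in\G$, where $g_k$ has a generating function $S_k$ with third derivatives bounded by $L_0$. Following Chaperon \cite{Ch}, put
\[
W=\sum_{k=0}^{N-1}\big[y_k(x_k-x_{k+1})+S_k(x_{k+1},y_k)\big],
\]
with one of the following boundary conditions:
\begin{itemize}
\item[$(P_m)$] for $m\in\Z^2$, we set $x_N=x_0+2\pi m_1$ and add $2\pi m_2x_0$ to $W$;
\item[$(D_a)$] for $a\in\R$, we fix $x_0=0$ and $x_N=a$.
\end{itemize}
The components of the gradient of $W$ are the errors in the relations \eqref{gf}. So critical points are orbits with $G(p)=p+2\pi m$ in the first case, and orbits from $\{x=0\}$ to $\{x=a\}$ in the second. For $0<\kappa\le1$, call a critical point \emph{$\kappa$-regular} if its Hessian has no eigenvalue in $(-\kappa,\kappa)$.

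\begin{lemma}\label{rob}
There is $c_0=c_0(L_0)\in(0,1)$, independent of $N$, such that the following hold when $\|g\|<c_0\kappa^3$.
\begin{itemize}
\item[1.] If $W$ has a $\kappa$-regular critical point, then $\sup|Gg-{\rm id}|$ is at least $2\pi|m|$ in case $(P_m)$, and at least $|a|$ in case $(D_a)$.
\item[2.] In case $(P_0)$, suppose that $W$ has $\nu$ such critical points modulo $2\pi\Z^2$, and that the fixed points of $Gg$ in $\R^2$ are nondegenerate. Then $Gg$ has at least $\nu/6$ fixed points modulo $2\pi\Z^2$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{gen}, $g=g_{-1}\cdots g_{-N'}$ with $\sum_{k<0}\|S_k\|_{L^\infty}<c_0\kappa^3$. Let $\widetilde W$ be the action of the factorization of $Gg$ indexed by $-N'\le k<N$. The variable $x_0$ enters the terms with $k\ge0$ only through $y_0x_0$. Therefore
\[
\widetilde W=W(x_{-N'},y_0,x_1,\dots,y_{N-1})+\sum_{k<0}(y_0-y_k)(x_{k+1}-x_k)+\sum_{k<0}S_k(x_{k+1},y_k).
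\]
Use $y_0-y_k$ and $x_{k+1}-x_k$, for $k<0$, as the additional coordinates. Then $\widetilde W$ is uniformly within $c_0\kappa^3$ of $W+\mathcal Q$, where $\mathcal Q$ is a nondegenerate quadratic form in the new coordinates.

Each variable of $W$ occurs in only one $S_k$. So the Hessian of $W$ is Lipschitz for the Euclidean and operator norms, with a constant depending only on $L_0$. Thus Lemma~\ref{link} applies for suitable $c_0$.

It gives $\inf|\nabla\widetilde W|=0$. There are then sequences that obey the boundary conditions and \eqref{gf} with arbitrarily small errors. The finitely many maps $g_k$ are Lipschitz, and point 1 follows.

In case $(P_0)$, $\widetilde W$ descends to the quotient by simultaneous translations in $2\pi\Z^2$. Its gradient consists of the differences $x_k-x_{k+1}$ and $y_{k+1}-y_k$, up to bounded terms. It therefore tends to infinity at infinity in the quotient. Its critical points correspond to the fixed points of $Gg$, and they are nondegenerate, as one sees by linearizing \eqref{gf}. The second part of Lemma~\ref{link} gives point 2.
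\end{proof}

For a periodic driver, we factor $f$ once by Lemma~\ref{gen}, and repeat this factorization for $G=f^n$.

\begin{lemma}\label{hyp}
Let $\Sigma\subset\T^2$ be a compact hyperbolic invariant set of $f$. There is $\kappa>0$ such that, for all $n$, every fixed point of $f^n$ in $\Sigma$ gives a $\kappa$-regular critical point for the corresponding condition $(P_m)$.
\end{lemma}

\begin{proof}
By \eqref{gf}, the equation $(\nabla^2W)\xi=r$ is equivalent to
\[
\xi_{k+1}=Dg_k\,\xi_k+B_kr_k,\qquad k\in\Z/N\Z .
\]
Here $\xi_k,r_k\in\R^2$, the derivative is taken along the orbit, and the matrices $B_k$ are uniformly bounded. Extend $r$ periodically. Sum the stable components of the source forward, and the unstable components backward. This gives a periodic solution with
\[
|\xi_k|\le C\sum_{i\in\Z}e^{-c|k-i|}|r_i|,
\]
where $c$ and $C$ do not depend on the orbit. Young's inequality gives $|\xi|\le C|r|$.
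\end{proof}

\subsection{Generic periodic drivers}

\begin{lemma}\label{Lb}
Suppose that $f^q(p)=p+2\pi m$, where $m\ne0$ and $Df^q(p)$ is hyperbolic. There is $\delta>0$ such that, for each $R\ge1$, we have $\dist(f^n,\D(R))\ge\delta$ for some $n\le CR$. The assumption holds on an open and dense subset of $\mathcal P$.
\end{lemma}

\begin{proof}
Take $n=q\lceil R\rceil$. Apply Lemma~\ref{hyp} to the orbit of $p$, and then point 1 of Lemma~\ref{rob}. This gives the first claim with $\delta=c_0\kappa^3$.

The assumption is open. By (F5) and Lemma~\ref{gen}, for a dense set of drivers, some vector field $f^q-{\rm id}-2\pi m$ on $\T^2$ with $m\neq0$ has zeros, all nondegenerate. Their indices add up to $0$. At one of them we thus have $2-\operatorname{tr}Df^q=\det(Df^q-I)<0$, and this point is hyperbolic.
\end{proof}

\subsection{Chaotic drivers}
When the footpoints stay in a bounded cell, we count orbits instead of measuring their displacement. The averaging over perturbations below follows \cite{CGG}.

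\begin{lemma}\label{Lc}
Let $f$ have positive topological entropy. There is $\delta>0$ such that, for all $R,R'\ge1$,
\[
\dist(f^n,\K(R,R'))\ge\delta\quad\text{for some }\ n\le C\min\{R^2,R'\log(2R)\}.
\]
\end{lemma}

\begin{proof}
Take $\Sigma$ and $q$ from (F6). If $\Sigma$ contains a noncontractible periodic orbit, use Lemma~\ref{Lb} and the inclusion $\K(R,R')\subset\D(C\min\{R,R'\})$. Otherwise, for $n$ divisible by $q$, the action of $f^n$ with condition $(P_0)$ has at least $2^{n/q}$ critical points that are $\kappa$-regular. Put $\delta=c_0\kappa^3/3$.

Suppose that $\dist(f^n,\K(R,R'))<\delta$. Take a Hamiltonian $\Psi$ generating an element of $\K(R,R')$ within this distance, and mollify it in $p$ at scale $\lambda=\delta/(2R)$. The new time-one map $F=(X,Y)$ is within $2\delta$ of $f^n$. The mollified kernel of $\nabla^2\Delta^{-1}$ is bounded by $C(\lambda+|p|)^{-2}$. Hence $\ell_F=\sup|DF|\ge1$ satisfies
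\begin{equation}\label{DF}
\log\ell_F\le\int_0^1\|\nabla^2\Psi_\lambda\|_{L^\infty}dt\le C\min\{R/\lambda,\ R'\log(2/\lambda)\}.
\end{equation}

For $s\in\R^4$, put $\alpha(y)=s_1\cos y+s_2\sin y$ and $\beta(x)=s_3\cos x+s_4\sin x$. Let $h_s\in\G$ be the shear $y\mapsto y+\beta(x)$ followed by the shear $x\mapsto x+\alpha(y)$. Fix a ball $\mathcal B\subset\R^4$ centered at $0$, of radius at most $1$, on which $\|h_s\|\le\delta$. The equation $h_sF(p)=p$ reads
\[
\alpha(y)=x-X(p),\qquad\beta(X(p))=y-Y(p).
\]
Its solutions are $s=\Pi(p,\tau)$, with $\tau\in\R^2$, where
\begin{align*}
(s_1,s_2)&=(x-X)(\cos y,\sin y)+\tau_1(-\sin y,\cos y),\\
(s_3,s_4)&=(y-Y)(\cos X,\sin X)+\tau_2(-\sin X,\cos X).
\end{align*}
On $\Pi^{-1}(\mathcal B)\subset\T^2\times\R^2$, the quantities $|\tau|$, $|x-X|$ and $|y-Y|$ are at most $1$. So the Jacobian of $\Pi$ is at most $C\ell_F^2$ there. By the area formula and Sard's theorem, some regular value $s\in\mathcal B$ has at most $C\ell_F^2$ preimages.

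For this $s$, the map $h_sF$ has at most $C\ell_F^2$ fixed points modulo $2\pi\Z^2$, all nondegenerate. Its distance to $f^n$ is less than $3\delta$. Lemma~\ref{rob} gives $2^{n/q}\le C\ell_F^2$. By \eqref{DF}, $n\le C\min\{R^2,R'\log(2R)\}$. It remains to choose the first multiple of $q$ above this bound.
\end{proof}

\subsection{Random drivers}

\begin{lemma}\label{Ld}
Almost surely, the driver \eqref{random} has the following property. For each $R\ge1$ there is $n\le CR^2$ such that $\dist(f_{i,i+n},\D(R))\ge cn^{-6}$ for a set of integers $i$ of density at least $\frac12$.
\end{lemma}

\begin{proof}
The map $f_{k,k+1}$ has the generating function $A\cos(y+\theta_{2k})+A\cos(X+\theta_{2k+1})$. Let $(x_k,y_k)$ be the orbit of the origin, and put
\[
\omega_{2k}=y_k+\theta_{2k},\qquad\omega_{2k+1}=x_{k+1}+\theta_{2k+1}.
\]
Each position depends only on earlier phases. So the $\omega_l$ are independent and uniform modulo $2\pi$. Since $x_n=-A\sum_{k<n}\sin\omega_{2k}$, the central limit theorem gives $|x_n|\ge c\sqrt n$ with probability at least $\frac34$, for large $n$.

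For the condition $(D_{x_n})$, the Hessian $\mathsf H$ at this orbit is a symmetric tridiagonal matrix of size $2n-1$. Its off-diagonal entries are fixed, and its diagonal entries $v_l=-A\cos\omega_l$ are independent. We use Wegner's argument \cite{We}. By Schur's formula,
\[
(\mathsf H-{\rm i}\kappa)^{-1}_{ll}=(v_l-w_l)^{-1},
\]
where $w_l$ is independent of $v_l$ and $\operatorname{Im}w_l\ge\kappa$. For every interval $I$ we have $\mathbb P(v_l\in I)\le C|I|^{1/2}$. A dyadic decomposition around $\operatorname{Re}w_l$ then gives $\mathbb E\operatorname{Im}(v_l-w_l)^{-1}\le C\kappa^{-1/2}$.

An eigenvalue in $(-\kappa,\kappa)$ forces $\operatorname{Im}\operatorname{tr}(\mathsf H-{\rm i}\kappa)^{-1}\ge1/(2\kappa)$. By Markov's inequality, this has probability at most $Cn\kappa^{1/2}$, which is at most $\frac14$ for $\kappa=cn^{-2}$.

So, with probability at least $\frac12$, the orbit is $cn^{-2}$-regular and $|x_n|\ge c\sqrt n$. Apply the ergodic theorem to the shifts of this event, for each of the countably many large $n$. Given $R$, choose $n\le CR^2$ with $c\sqrt n>R$, and use point 1 of Lemma~\ref{rob}.
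\end{proof}

\section{End of the proofs}\label{s:end}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
We may assume $\av J<\infty$. Then $\av M\le C\av J<\infty$, and $V=2\eta J$ is a voltage. Point 1 of Lemma~\ref{L3} gives \eqref{main}. The rest of Theorem~\ref{T1} was proved in Sections~\ref{s:phys} and \ref{ss:lin}.

Point 2 of Lemma~\ref{L3} and Lemma~\ref{La}, used with $R=C_0(1+M_0)$, give (a). With Lemmas~\ref{Lb}, \ref{Lc} and \ref{Ld}, the same point gives respectively
\[
\eta\av J\ge\frac cR,\qquad
\eta\av J\ge\frac c{\min\{R^2,R'\log(2R)\}},\qquad
\eta\av J\ge\frac c{R^{14}} .
\]
Since $R=C_0(1+\av M)\le CR'$ and $R'=C_0(1+\av J)$, statements (b), (c) and (d) follow. \qed

\subsection{Proof of Theorem \ref{T3}}
As above, every voltage satisfies $\av V\ge c_1(M_0)>0$. By Lemma~\ref{L2},
\[
C\big(\av{\Gamma_\ell}+\ell+\eta M_0/\ell\big)\ge c_1,
\]
which gives the first claim.

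Now let $\eta=0$, with $u$ and $b$ bounded. On a slice with no common discontinuity, $\sup_po_\ell(u)o_\ell(b)\to0$ by compactness of $\T^2$. If this held on almost every slice, we would have $\Gamma_\ell\to0$ in $L^1_{\rm loc}$. Then $V=0$ would be a voltage, a contradiction. \qed

\subsection{Proof of Theorem \ref{T4}}
Let $F_t:\R^2\to\R^2$ map the lower end of a field line to its upper end. By \eqref{bc3} and flux conservation, it is an area-preserving diffeomorphism that commutes with $2\pi\Z^2$ and is smooth in $t$. Let $U_t(p)$ be the integral of $E$ along the line issued from $p$. Since $B\times v$ is normal to $B$,
\[
\osc U_t\le V(t):=2\eta\Lambda\|\operatorname{curl}B(t)\|_{L^\infty}.
\]

Fix an arc from $p$ to $p'$ on the lower plate. The surface swept by its field lines carries no magnetic flux at any time. By Faraday's law, the circulation of $E+w\times B$ around its boundary vanishes, where $w$ is the velocity of the boundary. The lower arc contributes nothing, and the two sides contribute $U_t(p)-U_t(p')$. On the upper plate, $w=\partial_tF_t\circ F_t^{-1}$, and we obtain
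\[
\nabla H+(w_2,-w_1)=\nabla(U_t\circ F_t^{-1}),\qquad\text{that is,}\qquad
w=\nabla^\perp(H-U_t\circ F_t^{-1}).
\]
Thus $F_{s+n}F_s^{-1}$ belongs to $\D(2\Lambda)$, and by \eqref{lip} it is within $\int_s^{s+n}V$ of $f_{s,s+n}$. By \eqref{shift}, with $i=\lfloor s\rfloor$,
\[
\dist\big(f_{i,i+n},\D(2\Lambda+C)\big)\le\int_s^{s+n}V .
\]
Apply Lemma~\ref{Lb} or Lemma~\ref{Ld} and average in $s$. This gives $\av V\ge c\Lambda^{-k}$. \qed

\appendix
\section{Toolbox}\label{s:tools}
We use the following results from the literature.
\begin{itemize}
\item[(F1)] (Hofer \cite{Ho}.) If the time-one map of a compactly supported Hamiltonian $K$ on $\R^2$ displaces from itself an open topological disc of area $a$, then $\int_0^1\osc K\ge a$.
\item[(F2)] (Schwarz \cite{Sc}.) The action spectrum of $g\in\G$ is the set of actions of its contractible fixed points, computed with a Hamiltonian of zero mean. It depends only on $g$, and it is compact and nowhere dense. There is a function $\sigma:\G\to\R$ such that $\sigma(g)$ belongs to this spectrum and $|\sigma(g)-\sigma(g')|\le\dist(g,g')$.
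\item[(F3)] (Moser's twist theorem \cite{SM}.) Consider an elliptic periodic point of a smooth area-preserving map. Suppose that its multipliers are not roots of unity of order at most $4$, and that its first Birkhoff coefficient is nonzero. Then every neighborhood contains an annulus around the point in which the return map, and every $C^\infty$-close area-preserving map, has an invariant curve surrounding the point.
\item[(F4)] (Alizadeh and Shelukhin \cite{AS}.) If $f\in\G$ and $f\ne{\rm id}$, then $\inf_{n\ge1}\|f^n\|>0$.
\item[(F5)] (Le Calvez and Tal; see Le Calvez and Sambarino \cite[Theorem 1.1]{LS}.) The maps with a noncontractible periodic orbit contain a $C^\infty$-open and dense subset of $\G$. Moreover, for a residual subset of $\G$, the fixed points on $\T^2$ of all iterates are nondegenerate (Robinson; see \cite[Section 1.2]{LS}).
\item[(F6)] (Katok \cite{Ka}.) A smooth diffeomorphism $f$ of $\T^2$ with positive entropy has a horseshoe. In particular, there are a compact hyperbolic invariant set $\Sigma$ and $q\ge1$ such that $f^{ql}$ has at least $2^l$ fixed points in $\Sigma$ for every $l\ge1$.
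\end{itemize}

The first lemma is standard.

\begin{lemma}[Generating functions]\label{gen}
The map generated by $K$ is a finite product of maps with generating functions $S_k$ such that $\sum\|S_k\|_{L^\infty}\le\int_0^1\osc K$. An element of $\G$ that is $C^1$-close to the identity has small norm. Every $C^\infty$-small perturbation in $\G$ of a period map comes from a small perturbation of the driver in $\mathcal P$.
\end{lemma}

\begin{proof}
Differentiating \eqref{gf} shows that a family $S_t$ with $S_{t_0}=0$ describes the flow of $K$ when
\begin{equation}\label{HJ}
\partial_tS_t(X,y)=K_t\big(X,y-\partial_XS_t(X,y)\big).
\end{equation}
Normalize $K$ to have zero mean, so that $|K_t|\le\osc K_t$. Solving \eqref{HJ} on successive short intervals gives the first claim.

If $g\in\G$ is $C^1$-close to the identity, the form $(X-x)\,dy+(y-Y)\,dX$ is closed. Its periods vanish because $g$ is Hamiltonian. Its primitive $S$ of zero mean is periodic and $C^2$-small. Taking $S_t=a(t)S$ in \eqref{HJ}, where $a$ increases from $0$ to $1$, defines a Hamiltonian $K$ that generates $g$, with $\int\osc K=\osc S$.

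If $g$ is $C^\infty$-close to the identity, then $K$ is $C^\infty$-small. Choose $a$ constant near $0$ and $1$. Then $H_t+K_t\circ f_{0,t}^{-1}$, minus its mean, extends to a periodic driver with period map $fg$.
\end{proof}

\begin{lemma}[Persistence of critical points]\label{link}
Let $\mathcal M$ be $\R^d$, or its quotient by a group of translations whose nonzero elements have length at least $2\pi$. Let $W$ be smooth on $\mathcal M$, with an $L$-Lipschitz Hessian, $L\ge1$. Suppose that $W$ has $\nu\ge1$ critical points that are $\kappa$-regular. Let $\mathcal Q$ be a nondegenerate quadratic form on $\R^e$, and let $\widetilde W$ be smooth on $\mathcal N=\mathcal M\times\R^e$, with
\[
|\widetilde W-W-\mathcal Q|\le\delta:=\kappa^3/(120L^2).
\]
Then $\inf|\nabla\widetilde W|=0$. If moreover $|\nabla\widetilde W|\to\infty$ at infinity and the critical points of $\widetilde W$ are nondegenerate, there are at least $\nu/6$ of them.
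\end{lemma}

\begin{proof}
After a linear change of variables, $\mathcal Q=|\zeta^+|^2-|\zeta^-|^2$. Put $r=\kappa/(2L)$. By Taylor's formula for $\nabla W$, the given critical points $\xi_i$ are at mutual distances at least $4r$. Let $D_i^\pm$ be the closed discs of radius $r$, centered at $(\xi_i,0)$, in the positive and negative spectral subspaces of the Hessian of $W+\mathcal Q$. Discs with different indices $i$ are disjoint. On $D_i^\pm$, at distance $\rho$ from the center,
\[
\pm\big(W+\mathcal Q-W(\xi_i)\big)\ge\tfrac12\kappa\rho^2-\tfrac16L\rho^3\ge\tfrac13\kappa\rho^2 .
\]
On $\partial D_i^\pm$ the right-hand side equals $10\delta$.

Fix $a\in\delta\Z$, and consider the indices $i$ with $W(\xi_i)\in[a,a+\delta)$. Choose regular values $a'\in(a-3\delta,a-2\delta)$ and $a''\in(a+2\delta,a+3\delta)$ of $\widetilde W$. For any two such indices $i,k$, there are inclusions of pairs
\[
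(D_i^-,\partial D_i^-)\subset\big(\{\widetilde W\le a''\},\{\widetilde W\le a'\}\big)\subset(\mathcal N\setminus\partial D_k^+,\ \mathcal N\setminus D_k^+).
\]
Use homology with coefficients in $\Z/2$. By excision, the homology of the last pair is generated by a disc meeting $D_k^+$ once, transversally. So the class of $D_i^-$ has nonzero image if $i=k$, and zero image otherwise. The classes of the $D_i^-$ are therefore independent in the homology of the middle pair.

If $|\nabla\widetilde W|$ had a positive lower bound, the flow of $-\nabla\widetilde W/|\nabla\widetilde W|^2$ would be complete, and this homology would vanish. This proves the first claim. Under the additional assumptions, the Morse inequalities show that $\{|\widetilde W-a|<3\delta\}$ contains at least as many critical points as there are such indices $i$. Sum over $a\in\delta\Z$. Each critical point is counted at most six times.
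\end{proof}

\section{Existence of weak solutions}\label{s:ex}

\begin{lemma}
Let $\mu,\eta>0$, and let $u_0=\nabla^\perp\phi_0$ and $b_0=\nabla^\perp\psi_0$ belong to $L^2(\Omega)$. Then \eqref{rmhd}--\eqref{bc} has a global weak solution with these initial data.
\end{lemma}

\begin{proof}
Let $P_N$ project onto divergence-free fields with transverse frequencies $0<|k|\le N$. For $Z^\pm=u\pm b$, consider
\[
(\partial_t\mp\partial_z)Z^\pm+P_N(Z^\mp\cdot\nabla Z^\pm)=\Delta(\mu u\pm\eta b),
\]
with $u=0$ at $z=0$, with $u=P_N\nabla^\perp H$ at $z=1$, and with bounded approximations of the data. This is a finite semilinear hyperbolic system in $(t,z)$, solved along characteristics. The nonlinear term is orthogonal to $Z^\pm$ in $L^2(\T^2)$. So $e^\pm=\|Z^\pm\|^2_{L^2(\T^2)}$ stays bounded on bounded time intervals, and the solution is global.

The energy estimate for $(u-zP_N\nabla^\perp H,b)$ and Gronwall's lemma bound $Z^\pm$ in $L^\infty(0,T;L^2)$ and $\nabla Z^\pm$ in $L^2(0,T;L^2)$, uniformly in $N$. Hence $(\partial_t\mp\partial_z)e^\pm$ is bounded in $L^1$. Multiplying it by $z$ and by $1-z$ bounds the traces of $e^\pm$ on the plates in $L^1(0,T)$. Integration along characteristics now gives $e^\pm(t,z)\le a^\pm(z\pm t)$, with $a^\pm$ bounded in $L^1(\R)$. Consequently
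\[
\int_0^T\!\!\int_0^1e^+e^-\,dz\,dt\le\tfrac12\|a^+\|_{L^1}\|a^-\|_{L^1}.
\]
Each transverse Fourier coefficient of $(\partial_t\mp\partial_z)Z^\pm$ is therefore bounded in $L^2$ in $(t,z)$.

Extract a weakly convergent subsequence. By the div--curl lemma \cite{Ta}, each product of a Fourier coefficient of $Z^+$ with one of $Z^-$ converges to the product of the weak limits. The convergence holds weakly in $L^2$, by the last bound. High transverse frequencies are uniformly small in $L^2$, so $Z^+\otimes Z^-$ converges weakly in $L^1$ to the expected limit. All nonlinear terms are of this type, since $u\cdot\nabla\psi=\frac12\det(Z^+,Z^-)$. We can thus pass to the limit in \eqref{weak}, in the momentum equation and in the initial conditions.
\end{proof}

\end{document}
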